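# Measures of maximal entropy for cohomologically hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guedj conjectured that a meromorphic self-map with one dominant dynamical degree has a unique measure of maximal entropy, which is mixing, hyperbolic, and describes the distribution of periodic points. We prove this in all dimensions for holomorphic maps of compact Kähler manifolds and for rational maps defined over $\overline{\mathbb Q}$. For arbitrary meromorphic maps with a dominant degree, we prove uniqueness among adapted measures. We also show that a holomorphic map with a dominant degree always has simple action on cohomology. The main tool is an inequality that cuts orbits into nearly independent pieces by solving a Monge–Ampère equation.

## 1. Introduction

Let $f$ be a dominant meromorphic self-map of a connected compact Kähler manifold $(X,\omega)$ of dimension $k$, with indeterminacy set $I$. Put
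$$\omega_j=(f^j)^*\omega,\qquad \delta_i(n)=\int_X\omega_0^{k-i}\wedge\omega_n^i,\qquad d_i=\lim_n\delta_i(n)^{1/n}.$$
The map is *cohomologically hyperbolic* if one dynamical degree $d=d_s$ is strictly larger than all the others.

An *invariant measure* is a Borel probability $\nu$ with $\nu(I)=0$ and $f_*\nu=\nu$. Its entropy satisfies $h(\nu)\le\log d$ [DS1]. We call $\nu$ *maximal* if $h(\nu)=\log d$, and *adapted* if $\log\operatorname{dist}(\cdot,I\cup\operatorname{Crit}f)$ is $\nu$-integrable (no condition if this set is empty).

Let $P_n$ be the set of isolated fixed points of $f^n$ whose orbit avoids $I$, taken without multiplicity. Let $SP_n\subset P_n$ consist of the saddles with $s$ expanding and $k-s$ contracting directions.

Guedj conjectured [Gu1, Conjecture 3.2] that a cohomologically hyperbolic map has a unique maximal measure, that this measure is mixing and hyperbolic, and that saddle periodic points equidistribute towards it.

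### Previous results

The case $s=k$ is known; see [Gu2, DNT] and the references there. **From now on $f$ is cohomologically hyperbolic, $1\le s\le k-1$, and $r=k-s$.** The main known results in this range are the following.

* The conjecture holds for Hénon maps [BLS]. It holds for automorphisms with *simple action on cohomology*, meaning that $d$ is a simple eigenvalue of $f^*$ on $H^*(X,\mathbb C)$ and the only one of maximal modulus. For these, following Cantat's work on surfaces [Ca], the measure is due to Dinh–Sibony [DS2], uniqueness to De Thélin–Dinh [DTD], and equidistribution to Luo–Zhou [LZ1].
* With indeterminacy, existence is known for special classes. These include surface maps under energy conditions [BD, Du, DDG], birational surface maps over number fields [JR], and generic birational maps of $\mathbb P^k$ in certain families [DTV].
* Luo–Zhou [LZ2] proved that $\#P_n=O(d^n)$ and that there are finitely many ergodic adapted maximal measures. They proved that there is at most one if the isolated periodic points, with multiplicity, number at most $d^n+o(d^n)$. They verified this bound for algebraically stable maps of surfaces and of $\mathbb P^k$.
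* For rational maps, Xie [Xie] proved that periodic points are Zariski dense. Li [Li] proved $\#P_n\sim d^n$ for birational maps of surfaces.

### New results

Put $V(n)=\delta_s(n)$ and define probability measures
$$\eta_n=\frac{\omega_0^r\wedge\omega_n^s}{V(n)},\qquad \mu_n=\frac1n\sum_{j=0}^{n-1}(f^j)_*\eta_n .$$

**Theorem A.** *Suppose that $f$ is holomorphic, or that $X$ is projective and $X,f$ are defined over $\overline{\mathbb Q}$.*

1. *The measures $\mu_n$ converge to an adapted maximal measure $\mu$, which gives no mass to proper analytic subsets.*
2. *$\mu$ is the only maximal measure, adapted or not. Moreover, if $\nu_i$ are invariant and $h(\nu_i)\to\log d$, then $\nu_i\to\mu$.*
3. *$\mu$ is mixing and its natural extension is Bernoulli. It has $s$ Lyapunov exponents $\ge\frac12\log(d_s/d_{s-1})>0$ and $r$ exponents $\le\frac12\log(d_{s+1}/d_s)<0$.*
4. *The uniform measures on $P_n$ and on $SP_n$ converge to $\mu$, and $(1-o(1))d^n\le\#SP_n\le\#P_n\le Cd^n$. If $f$ is holomorphic, then $\#P_n\sim d^n$.*

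**Theorem B.** *Every cohomologically hyperbolic meromorphic map has at most one adapted maximal measure. If it exists, it equals $\lim\mu_n$, satisfies A(3), and is the limit distribution of a set of $(1+o(1))d^n$ points of $SP_n$.*

**Theorem C.** *Every cohomologically hyperbolic holomorphic map has simple action on cohomology.*

So the standing hypothesis of [DTD] and [LZ1] follows from the inequalities $d_{s-1}<d_s>d_{s+1}$.

**Theorem D.** *Let $(X_t,f_t)_{t\in T}$ be an irreducible algebraic family, defined over $\overline{\mathbb Q}$, of rational self-maps of projective manifolds. Suppose its geometric generic member is cohomologically hyperbolic. Then $f_t$ has an adapted maximal measure for Lebesgue almost every $t\in T(\mathbb C)$.*

*Consequently $(1-o(1))d^n\le\#P_n\le Cd^n$ for every cohomologically hyperbolic rational self-map of a complex projective manifold.*

The upper bound $Cd^n$ in these statements is the one from [LZ2]. Two points are not settled here. We do not prove existence for every meromorphic map. For non-holomorphic maps, we do not show that $C$ can be replaced by $1+o(1)$.

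### Method

Popovici [Po] used Yau's theorem to bound $\int\alpha\wedge\beta$ by a product of two integrals, for closed positive forms $\alpha,\beta$; see also [LX]. We apply his argument to non-closed forms that carry observables of the past and of the future of an orbit. For a suitable reference class its constant is asymptotically sharp, which makes past and future nearly independent. The failure of closedness is controlled by the smaller dynamical degrees, as in [DTD, §4]. This yields large deviation estimates, and hence uniqueness.

Existence requires that typical orbits do not come too close to $I$. Over $\overline{\mathbb Q}$ we deduce this from heights, as Jonsson–Reschke [JR] did for surfaces.

## 2. Cutting orbits

Write $x_j=f^j(x)$, $S_n\varphi=\sum_{0\le j<n}\varphi\circ f^j$ and $H_n=\omega_0+\dots+\omega_n$. Let $\Gamma_n\subset X^{n+1}$ be the closure of the set of orbit segments. Its volume form is $H_n^k/k!$. Let $Y_n$ be a Kähler resolution of $\Gamma_n$.

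Integrals are taken over Zariski open subsets of $X$. Cohomological computations and integrations by parts take place on a Kähler model dominating the finitely many graphs involved. A *positive form* means a measurable strongly positive form. Constants $C$ may change from line to line.

Let $Z$ be a proper analytic set containing $I\cup\operatorname{Crit}f$; in §3 we take it equal to this set. Fix $\lambda:X\to[1,\infty]$, smooth off $Z$ and comparable to $1+|\log\operatorname{dist}(\cdot,Z)|$, such that $-\lambda$ is $\omega$-psh with analytic singularities. If $Z=\emptyset$, take $\lambda=1$. The Łojasiewicz inequality gives
$$\|Df\|+\|(Df)^{-1}\|+\|d\lambda\|\le e^{C\lambda}\quad\text{on }X\setminus Z.\tag{2.1}$$

Fix $\theta<1$ with $\theta d>\max_{i\ne s}d_i\ge1$. Then
$$\delta_i(n)\le C(\theta d)^n\quad(i\ne s),\qquad V(n)=(c+o(1))d^n\quad\text{for some }c>0.\tag{2.2}$$
The second estimate is a theorem of Hu [Hu, Theorem 1.5].

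**Lemma 2.1.** *Let $Y$ be a connected compact Kähler $k$-fold. Let $\Omega,\kappa$ be smooth closed semipositive $(1,1)$-forms, with $v=\int\Omega^k>0$ and $\kappa>0$ on a Zariski open set. There is $C$ with the following property.*

*Let $R\ge1$, and let $\alpha,\beta$ be positive forms of bidegrees $(i,i)$ and $(k-i,k-i)$ with $\alpha\wedge\beta\le e^R\kappa^k$. Then there are an $\Omega$-psh function $u$, smooth on a Zariski open set, with $-CR\le u\le0$, and a Borel set $G$ on which $\Theta:=\Omega+dd^cu\le e^{CR}\kappa$, such that*
$$\int\alpha\wedge\beta\le\binom ki\frac1v\int_G\beta\wedge\Theta^i\int_G\alpha\wedge\Theta^{k-i}+e^{-R}.$$

*Proof.* For a strictly positive $(1,1)$-form $\Theta$ we have, pointwise,
$$(\alpha\wedge\beta)\cdot\Theta^k\le\binom ki(\beta\wedge\Theta^i)\cdot(\alpha\wedge\Theta^{k-i}).\tag{2.3}$$
By bilinearity, this reduces to Hadamard's inequality $|a\wedge b|\le|a||b|$ for decomposable covectors, in the metric $\Theta$.

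Let $\rho=\alpha\wedge\beta$ have mass $m$; we may assume $m>0$. Choose a smooth volume form $\rho'$ of mass $m$ with $\|\rho-\rho'\|\le e^{-R}/4$. By [BEGZ, Theorems A–C], there is a bounded $\Omega$-psh function $w$, smooth on a Zariski open set, with $\sup w=0$ and $(\Omega+dd^cw)^k=(v/m)\rho'$.

Let $G$ be the set of smooth points where $w>2-CR$ and $\Omega+dd^cw\le e^{CR}\kappa$. The uniform Skoda estimate bounds $\int e^{-aw}\kappa^k$ for some $a>0$, independently of $w$. The integral $\int(\Omega+dd^cw)\wedge\kappa^{k-1}$ is also fixed. So for large $C$, Markov's inequality gives $\kappa^k(Y\setminus G)\le e^{-2R}/4$. Therefore $\int_G\min(\rho,\rho')\ge m-e^{-R}/2$.

Let $u$ be a regularized maximum of $w$ and $-CR$, equal to $w$ on $\{w>2-CR\}$. By (2.3) and Cauchy–Schwarz,
$$\binom ki\int_G\beta\wedge\Theta^i\int_G\alpha\wedge\Theta^{k-i}\ge\frac vm\Big(\int_G\sqrt{\rho\rho'}\Big)^2\ge v(m-e^{-R}).\qquad\square$$

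For smooth closed $\alpha,\beta$, letting $R\to\infty$ recovers the reverse Khovanskii–Teissier inequality [Po, LX]:
$$\int\Omega^k\int\alpha\wedge\beta\le\binom ki\int\beta\wedge\Omega^i\int\alpha\wedge\Omega^{k-i}.\tag{2.4}$$

For $J=(j_1\le\dots\le j_k)$ with entries in $[0,n]$, put
$$\omega_J=\omega_{j_1}\wedge\dots\wedge\omega_{j_k},\qquad D(J)=j_r+(n-j_{r+1}).$$
If $J$ contains the index $j$, then $D(J)\ge\min(j,n-j)$.

**Lemma 2.2.** *We have $\int\omega_J\le C\theta^{D(J)}d^n$. Hence $\sum_{D(J)\ge g}\int\omega_J\le C\theta^{g/2}d^n$ and $\int H_n^k\le Cd^n$.*

*Proof.* Put $M_i=\int\omega_0^i\wedge\omega_{j_{i+1}-j_i}\wedge\dots\wedge\omega_{j_k-j_i}$. Pulling back by $f^m$ multiplies integrals by $d_k^m$, so $\int\omega_J=d_k^{j_1}M_1$. Apply (2.4) with $\alpha=\omega_0^i$ and $\Omega=\omega_m$, where $m=j_{i+1}-j_i$. This gives $M_i\le C\delta_{k-i}(m)M_{i+1}$. With $j_0=0$ and $j_{k+1}=n$, we obtain
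$$\int\omega_J\le C\prod_{i=0}^k\delta_{k-i}(j_{i+1}-j_i).$$
Now use (2.2). The number of $J$ with a given value of $D(J)$ is polynomially bounded in that value. $\square$

We will also integrate by parts as follows. Let $u$ be $\Omega$-psh with $-R\le u\le0$. Let $S$ be a product, of the appropriate degree, of closed positive $(1,1)$-currents with bounded potentials. If $F$ is smooth and $dd^cF\ge-\gamma$ with $\gamma\ge0$, then
$$\int F\,dd^cu\wedge S=\int u\,dd^cF\wedge S\le R\int\gamma\wedge S.\tag{2.5}$$
If $dd^c\Phi\ge-\gamma$ with $\gamma$ smooth, closed and semipositive, then $dd^ce^\Phi\ge-e^\Phi\gamma$. Applying (2.5) to one factor at a time gives
$$\int e^\Phi(\Omega+dd^cu)^i\wedge S\le\int e^\Phi(\Omega+R\gamma)^i\wedge S.\tag{2.6}$$
By approximating $-\lambda$ with regularized maxima, we may allow positive multiples of $-\lambda\circ f^j$ in $\Phi$.

Call $\Theta$ *$(N,R)$-admissible* if $\Theta=\omega_0+\omega_N+dd^cu\ge0$ on $Y_N$, where $-R\le u\le0$ and $u$ is smooth on a Zariski open set.

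**Proposition 2.3 (cutting).** *Fix $N\ge0$ and $K\ge1$. Let $0\le p_1<\dots<p_K$ and $R\ge1$. Let $\beta,\alpha$ be positive forms of bidegrees $(r,r)$ and $(s,s)$, and let $F_1,\dots,F_{K-1}\ge0$ be Borel functions. Let $E$ be a Borel set on which $S_{p_K}\lambda\le R$ and on which $|\beta(x)|$, $|\alpha(x_{p_K})|$ and all $F_i(x_{p_i})$ are at most $e^R$. Then there are $(N,C_{N,K}R)$-admissible forms $\Theta_1,\dots,\Theta_K$ such that*
$$\int_E\prod_{i=1}^{K-1}F_i(x_{p_i})\;\beta\wedge(f^{p_K})^*\alpha\le V(N)^{-K}\prod_{i=0}^K\big(B_i+1+V(N)\big),$$
*where, for $0<i<K$,*
$$B_0=\int\beta\wedge(f^{p_1})^*\Theta_1^s,\qquad B_i=\int F_i\,\Theta_i^r\wedge(f^{p_{i+1}-p_i})^*\Theta_{i+1}^s,\qquad B_K=\int\Theta_K^r\wedge\alpha.$$

*Proof.* The left side equals $\int\alpha'\wedge\beta'$, where
$$\beta'=(f^{p_1})_*(1_E\beta),\qquad\alpha'=1_{f^{p_1}(E)}\prod_i(F_i\circ f^{p_i-p_1})\,(f^{p_K-p_1})^*\alpha .$$
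If $E\neq\emptyset$ then $p_1\le R$, so (2.1) gives $\alpha'\wedge\beta'\le e^{CR}\omega^k$.

Apply Lemma 2.1 on $Y_N$ with $\kappa=\omega_0$ and $\Omega=\omega_0+\omega_N$. Since $v\ge\binom ksV(N)$, the binomial coefficient cancels:
$$\int\alpha'\wedge\beta'\le V(N)^{-1}B_0\int_G\Theta_1^r\wedge\alpha'+1.$$
If $K=1$, the last integral is at most $B_1$. Otherwise it is an integral of the original type with $K-1$ cuts, in which $\beta,E,R$ are replaced by $F_1\Theta_1^r$, $G\cap f^{p_1}(E)$ and $CR$. Conclude by induction on $K$. $\square$

## 3. Uniqueness among adapted measures, and simple action

A *test function* is a smooth $\varphi$ with $|\varphi|\le1$ and $-\omega\le dd^c\varphi\le\omega$. Put $E_n=\{S_n\lambda\le\exp(n^{1/4})\}$.

**Proposition 3.1.** *For each $t\in(0,1]$ there are $N$ and $C_t$ with the following property. Fix $K\ge3$ and a test function $\varphi$. For all large $n$, with $\tau=tK/n$ and $\ell=\lfloor n/K\rfloor+N$,*
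$$d^{-n}\int_{E_n}e^{\tau S_n\varphi}H_n^k\le C_t\exp\Big(K\Big(t\int\varphi\,d\mu_\ell+2t^2\Big)\Big).$$

*Proof.* Put $p=\lfloor n/K\rfloor$ and $p'=n-(K-1)p$. The monomials of $H_n^k$ with $D(J)>p$ contribute $o(d^n)$. The sum of the others is at most $k!\,H_p^r\wedge(f^{(K-1)p})^*H_{p'}^s$.

Bound the weights on the first and last blocks by a constant. Apply Proposition 2.3 at the times $p,2p,\dots,(K-1)p$, with $R=C\exp(n^{1/4})$. By Lemma 2.2, the two end factors are at most $C_Nd^p$ and $C_Nd^{p'}$. Each of the $K-2$ middle factors has the form
$$B=\int e^{\tau S_p\varphi}\,\Theta^r\wedge(f^p)^*\Theta'^s.$$

Let $F$ be the weight obtained by keeping only the times $\sqrt p\le j\le p-\sqrt p$ in $S_p\varphi$. Uniformly,
$$e^{\tau S_p\varphi}=(1+o(1))F=(1+o(1))e^{tS_\ell\varphi/\ell}.$$
Also $dd^cF\ge-C\sum\omega_j$, with the sum over the retained times. By (2.5) and Lemma 2.2, replacing every factor $\Theta,\Theta'$ by $\omega_0+\omega_N$ costs at most $C_{N,K}R\,\theta^{\sqrt p/2}d^\ell=o(d^\ell)$.

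In $(\omega_0+\omega_N)^r\wedge(\omega_p+\omega_\ell)^s$, every monomial except $\omega_0^r\wedge\omega_\ell^s$ has $D\ge N$. Since $e^y\le1+y+y^2$ for $|y|\le1$, we obtain
$$B\le V(\ell)\Big(1+t\int\varphi\,d\mu_\ell+t^2+C\theta^N+o(1)\Big),$$
with $C$ independent of $N$.

By (2.2), choose $N$ so that $C\theta^N\le t^2/3$ and $cd^N/V(N)\le e^{t^2/3}$. Then for large $n$,
$$\frac{B+1+V(N)}{V(N)}\le d^p\exp\Big(t\int\varphi\,d\mu_\ell+2t^2\Big).$$
Multiplying the bounds proves the proposition. $\square$

The next lemma passes from one time scale to arbitrarily long times.

**Lemma 3.2.** *There are $\tau_0>0$ and $C$ with the following property. Let $\varphi$ be a test function, $M\ge1$ and $0<\tau\le\tau_0$. Put $\psi=\tau(\varphi-\lambda/M)$ and $y(n)=\log^+\big(d^{-n}\int e^{S_n\psi}H_n^k\big)$. If $\tau n\ge1$, then*
$$\liminf_{m\to\infty}\frac{y(m)}m\le\frac{y(n)+C+k\log(M\tau n)}n.$$

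*Proof.* It suffices to prove $y(2n)\le2y(n)+C+k\log(M\tau n)$ and to iterate along $2^in$.

Where $S_{2n}\lambda>2Mn$, the weight is at most $1$, so this set contributes at most $Cd^{2n}$. The monomials with $D(J)>n$ contribute at most $Ce^{2\tau n}\theta^{n/2}d^{2n}\le Cd^{2n}$, if $\tau_0$ is small.

To the rest, apply Proposition 2.3 with $N=0$, one cut at time $n$, $R=CMn$, $\beta=e^{S_n\psi}H_n^r$ and $\alpha=e^{S_n\psi}H_n^s$. Since $dd^cS_n\psi\ge-2\tau H_n$, inequality (2.6) gives
$$B_0\le C(M\tau n)^sd^ne^{y(n)},\qquad B_1\le C(M\tau n)^rd^ne^{y(n)}.\qquad\square$$

We also need a weighted form of Gromov's entropy bound [Gr1].

**Lemma 3.3.** *Let $\nu$ be invariant and $\psi=\varphi-a\lambda$, with $\varphi$ continuous and $a\ge0$. If $a>0$, assume $\int\lambda\,d\nu<\infty$. Then*
$$h(\nu)+\int\psi\,d\nu\le\liminf_n\frac1n\log\int e^{S_n\psi}H_n^k.$$

*Proof.* By ergodic decomposition, assume $\nu$ ergodic. Fix $\varepsilon>0$. By Birkhoff's theorem, there is a set of measure at least $1/2$ on which, for large $n$, we have $S_n\psi\ge n(\int\psi\,d\nu-\varepsilon)$. If $a>0$, we may also require $\max_{j\le n}\lambda(x_j)=o(n)$ uniformly on this set.

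Apply Katok's entropy formula [Ka] to the shift on $X^{\mathbb N}$. It shows that this set contains $e^{n(h(\nu)-\varepsilon)}$ points that are $(n,\varepsilon_0)$-separated, with $\varepsilon_0>0$ independent of $n$.

For large $n$, the balls of radius $e^{-\varepsilon n}$ in $X^{n+1}$ around their orbit segments are disjoint. By Lelong's inequality in products of charts, $\Gamma_n$ has volume at least $C^{-1}e^{-2k\varepsilon n}$ in each ball. By (2.1), $S_n\psi$ varies by $o(n)$ on each ball. Sum over the balls and let $\varepsilon\to0$. $\square$

**Proof of uniqueness and convergence in Theorem B.** Let $\nu$ be adapted and maximal. Let $\mu$ be the limit of $\mu_\ell$ along any convergent subsequence $\Lambda$. Let $\varphi$ be a test function with $\int\varphi\,d\mu=0$.

Fix $t$ and $M$. Take $K$ large, and then $\ell\in\Lambda$ large. Put $n=K(\ell-N)$ and $\tau=tK/n$. Outside $E_n$ we have $S_n\psi\le0$, so Proposition 3.1 gives $y(n)\le3t^2K+C'_t$. Lemmas 3.2 and 3.3 now give
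$$\tau\Big(\int\varphi\,d\nu-\frac1M\int\lambda\,d\nu\Big)\le\frac{3t^2K+C''_t+k\log(MK)}n\le4t\tau .$$
Since $t$ and $M$ are arbitrary, $\int\varphi\,d\nu\le0$. The same holds for $-\varphi$, so $\nu=\mu$. Thus $\nu$ is unique and $\mu_n\to\nu$. $\square$

**Mixing.** We use Ledrappier's argument [Le]. Since $d_i(f\times f)=\max_jd_jd_{i-j}$, the map $f\times f$ is cohomologically hyperbolic with dominant degree $d^2$. The relatively independent self-joining of the natural extension of $\nu$ over its Pinsker factor has entropy $2\log d$. It defines an adapted maximal measure for $f\times f$, so by uniqueness it is the product joining. Hence the Pinsker factor is trivial, and $\nu$ is mixing.

**Proof of Theorem C.** For smooth closed real forms $\beta,\alpha$ of bidegrees $(r,r)$ and $(s,s)$, put
$$b_n(\beta,\alpha)=\frac1{V(n)}\int\beta\wedge(f^n)^*\alpha,\qquad Q_n(\beta,\alpha)=b_{2n}(\beta,\omega^s)\,b_{2n}(\omega^r,\alpha)-b_{3n}(\beta,\alpha).$$
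The bilinear forms $b_n$ are uniformly bounded, and $Q_n(\omega^r,\omega^s)=0$.

Suppose $\beta,\alpha$ are positive. Apply (2.4) to $\beta$ and $(f^{3n})^*\alpha$, with $\Omega=\omega_n+\omega_{2n}$. By Lemma 2.2,
$$V(n)V(3n)\,b_{3n}(\beta,\alpha)\le V(2n)^2\big(b_{2n}(\beta,\omega^s)+o(1)\big)\big(b_{2n}(\omega^r,\alpha)+o(1)\big).$$
By (2.2), this says $Q_n(\beta,\alpha)\ge-o(1)$.

For general $\beta,\alpha$ and small $\varepsilon$, the forms $\omega^r\pm\varepsilon\beta$ and $\omega^s\pm\varepsilon\alpha$ are positive. The four numbers $Q_n(\omega^r\pm\varepsilon\beta,\omega^s\pm\varepsilon\alpha)$ are each $\ge-o(1)$ and have sum zero. So each tends to zero, and $Q_n(\beta,\alpha)\to0$.

By Poincaré duality, the operators $d^{-n}(f^n)^*$ on $H^{s,s}$ are bounded, and every limit of $d^{-3n}(f^{3n})^*$ has rank at most one. The rank of such a limit is the number of eigenvalues of modulus $d$, counted with multiplicity. By (2.2) there is exactly one, and it equals $d$. On every other $H^{p,q}$, the spectral radius is at most $\sqrt{d_pd_q}<d$ by [Di]. $\square$

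## 4. Existence

We use two conditions on the approach of orbits to $Z$. They are verified in §6.

* **(T1)** $\liminf_n\int\lambda\,d\mu_n<\infty$.
* **(T2)** There are $C$ and $\kappa\in(0,1]$ such that $\int_{\{\lambda(x_j)\ge R\}}H_n^k\le CnR^{-\kappa}d^n$ for all $n\ge1$, $0\le j\le n$ and $R\ge1$.

**Proposition 4.1.** *Suppose that $f$ is holomorphic, or that $X\subset\mathbb P^e$ and $f=[P]$ for a tuple $P$ of homogeneous polynomials whose common zeros on $X$ lie in $Z$. If (T1) holds, then $f$ has an adapted maximal measure.*

The scheme of proof is that of [DTV], where convergence of the logarithmic integrals is assumed. Here boundedness is enough.

*Proof.* Pass to a subsequence with $\int\lambda\,d\mu_n\le C_0$ and $\mu_n\to\mu$. Then $\int\lambda\,d\mu\le C_0$, so $\mu$ is invariant and adapted.

**Claim.** Given $M,\varepsilon>0$, there are $\rho>0$ and $C$ such that the following holds. For every $n$ and every $a\in X$ with $S_n\lambda(a)\le Mn$, the set
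$$A=\{x:\ S_n\lambda(x)\le Mn,\ \operatorname{dist}(x_j,a_j)\le\rho\text{ for }0\le j\le n\}$$
satisfies $\int_A\omega_0^r\wedge\omega_n^s\le Ce^{\varepsilon n}$.

Assume the claim. Take a finite partition $\xi$ of diameter at most $\rho$ with $\mu$-null boundaries. Since $\eta_n\{S_n\lambda\le Mn\}\ge1-C_0/M$, the $\eta_n$-entropy of $\bigvee_{j\le n}f^{-j}\xi$ is at least
$$(1-C_0/M)\,n(\log d-\varepsilon)-O(1).$$
Each iterate of $f$ is continuous on an open set of full $\mu$-measure, so Misiurewicz's argument from the proof of the variational principle applies. It gives $h(\mu)\ge(1-C_0/M)(\log d-\varepsilon)$. Hence $\mu$ is maximal.

To prove the claim we use the Yomdin–Gromov lemma [Yo, Gr2]. Let $Q=[0,1]^{2k}$, and let $g$ be a $C^q$ map from $Q$ to a fixed Euclidean space, with $\|D^qg\|\le\Lambda$ and $\Lambda\ge1$. Then the preimage of a unit ball is covered by the images of at most $C_q\Lambda^{2k/q}$ maps $\vartheta:Q\to Q$ such that the derivatives of orders $1,\dots,q$ of $\vartheta$ and of $g\circ\vartheta$ are bounded by $1$.

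Consider the projective case. Let $z_j$ be $\rho^{-1}$ times a unitary affine chart centred at $a_j$. A *piece at time $j$* is a $1$-Lipschitz map $\sigma:Q\to X$ whose image meets $A$, such that $z_j\circ f^j\circ\sigma$ is defined and has derivatives of orders $1,\dots,q$ bounded by $1$. The set $A$ is covered by boundedly many pieces at time $0$. A piece at time $n$ has bounded $\omega_0^r\wedge\omega_n^s$-mass. So it suffices to count the pieces needed at time $n$.

Fix integers $q,b,L$. Call the step $j$ *bad* if $\lambda(a_j)>L$. Divide $[0,n)$ into single bad steps and runs of at most $b$ good steps. This can be done with at most $n/b+2Mn/L+1$ segments.

*A good run $[j,j')$.* If $\rho$ is small in terms of $q,b,L$, the derivatives of orders $2,\dots,q$ of $z_{j'}\circ f^{j'-j}\circ z_j^{-1}$ are at most $1$ on the relevant ball. Its first derivative is at most $\exp(C\sum_{j\le i<j'}\lambda(a_i))$. So the number of pieces is multiplied by at most $C_q\exp\big(\frac Cq\sum_{j\le i<j'}\lambda(a_i)\big)$.

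*A bad step $j$.* Normalize $P$ so that $|P|\le1$ on the ball of radius $2$. Use unitary homogeneous coordinates adapted to $a_j$ in the source and to $a_{j+1}$ in the target. Write
$$(v_0,v')=2^mP(1,\rho z_j),\qquad\text{so that}\qquad z_{j+1}\circ f=v'/(\rho v_0).$$
For $x\in A$ there is an integer $m=m_j(x)\in[0,C\lambda(x_j)]$ such that $1\le|v_0|\le2$ and $|v'|\le C\rho$ at $x_j$.

Fix $m$. On a piece, the map $g=(v_0,v'/\rho)$ satisfies $\|D^qg\|\le C_q2^m$. Apply the lemma to $g$. After a bounded further subdivision, $|v_0|\ge1/2$ on each relevant cube, so $v'/(\rho v_0)$ has bounded derivatives there. Thus, for each value of $m$, the number of pieces is multiplied by at most $C_q2^{2km/q}$.

The sequences $(m_j)$, indexed by the bad steps, satisfy $\sum m_j\le CMn$. Their number is at most $2^{CMn/q}(\sum_{m\ge0}2^{-m/q})^{Mn/L}$. The total number of pieces is therefore
$$O\big(C_q^{\,n/b+Mn/L}e^{CMn/q}\big).$$
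Choosing $q$, then $b$ and $L$, and then $\rho$ proves the claim.

For holomorphic $f$, use charts from a finite atlas and treat every step as good. $\square$

## 5. Uniqueness among all invariant measures

**Proposition 5.1.** *Assume (T2) and $\mu_n\to\mu$. Let $\varphi$ be a test function with $\int\varphi\,d\mu=0$, and let $0<\delta<1$. Then there are $\tau>0$ and $C$ such that*
$$\int e^{\tau S_n\varphi}H_n^k\le Cd^ne^{2\delta\tau n}\quad\text{for all }n.$$

By Lemma 3.3, this gives $h(\nu)+\tau\int\varphi\,d\nu\le\log d+2\delta\tau$ for every invariant $\nu$. Since $\delta$ and the sign of $\varphi$ are arbitrary, the conclusion of Theorem A(2) follows.

*Proof.* For $J$ in $[0,n]$, write $\omega_J=\omega_{J^-}\wedge\omega_{J^+}$, where $J^-$ consists of the first $r$ indices. Call $[j_r,j_{r+1}]$ the *core* of $J$. Put $\Phi_{a,b}=\tau\sum_{a\le j<b}\varphi\circ f^j$ and
$$W(n)=\max\Big(1,\ \max_J\ \theta^{-D(J)/4}d^{-n}\int e^{\Phi_{j_r,j_{r+1}}}\omega_J\Big).$$
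For small $\tau$, the sum $\sum_Je^{\tau D(J)}\theta^{D(J)/4}$ is bounded. So it suffices to prove $W(n)\le Ce^{2\delta\tau n}$. Below, $\tau$ is small and all constants are independent of it.

**Step 1: end blocks.** Let $p$ lie in the core, and let $\Theta$ be $(0,R)$-admissible with $R\ge2$. We claim that
$$\int e^{\Phi_{j_r,p}}\omega_{J^-}\wedge(f^p)^*\Theta^s\le CR^{C\tau}\theta^{j_r/4}d^pW(p).\tag{5.1}$$

Put $g=\lceil C'\log R\rceil$, with $C'$ a large constant. Delete the times $j\ge p-g$ from the weight, at the cost of a factor $e^{\tau g}$. By (2.6), we may then replace $(f^p)^*\Theta$ by $2\omega_p+R\sum_{j_r\le j<p-g}\omega_j$.

Expand, and let $p-i$ be the smallest new index of a monomial. Then $i=0$ or $i>g$, and the monomial has $D=j_r+i$ in $[0,p]$. Its weight differs from the one in the definition of $W(p)$ by a factor at most $e^{\tau(g+i)}$. The left side of (5.1) is therefore at most
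$$Ce^{2\tau g}\Big(1+\sum_{i>g}(Ri)^ke^{\tau i}\theta^{i/4}\Big)\theta^{j_r/4}d^pW(p).$$
The bracket is bounded if $C'$ is large. This proves (5.1).

The symmetric argument bounds the block to the right of $p$ by $CR^{C\tau}\theta^{(n-j_{r+1})/4}d^{n-p}W(n-p)$. Since $\theta d\ge1$, these bounds absorb the additive constants in Proposition 2.3.

**Step 2: a recursion.** We claim that for large $n$,
$$W(n)\le C_2n^{C_2\tau}W(\lfloor n/2\rfloor)W(\lceil n/2\rceil)+\frac1n\max_{a+b<n}W(a)W(b),\tag{5.2}$$
with $C_2\ge1$.

If $D(J)>n/3$, Lemma 2.2 bounds the term of $J$ in $W(n)$ by a constant. So assume $D(J)\le n/3$, and fix a large constant $B$. On the set $\{\max_{j<n}\lambda(x_j)\le n^B\}$, cut once at $\lfloor n/2\rfloor$, with $N=0$. Step 1 gives the first term of (5.2).

Up to a null set, the remaining points lie in the sets
$$E_{R,t}=\{\lambda(x_t)\ge R,\ \max_{j<n}\lambda(x_j)\le2R\},\qquad0\le t<n,\quad R=2^in^B,\ i\ge0.$$
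On $E_{R,t}$ we have $S_n\lambda\le R^2$. Let $g$ be the least integer with $\theta^g\le R^{-3}$, and let $t'$ be the point of the core nearest to $t$.

Cut at $p=t'-g$ if this time is in the core; otherwise put $p=0$ and make no left cut. Likewise cut at $q=t'+g$ if this time is in the core; otherwise put $q=n$. Proposition 2.3 supplies $(0,CR^2)$-admissible forms at the cuts, and Step 1 bounds the outer blocks.

The middle block $[p,q]$ contains $t$, and we keep the indicator of $\{\lambda(x_t)\ge R\}$ in it. Its weight is at most $e^{2\tau g}\le CR^{C\tau}$. We estimate its unweighted mass in two ways.

First, let $D'$ be the part of $D(J)=j_r+(n-j_{r+1})$ coming from the uncut sides. By Lemma 2.2, the mass is at most $C\theta^{D'}d^{q-p}$.

Second, bound the indicator by $w(x_t)$, where $0\le w\le1$, $w=0$ on $\{\lambda\le R/2\}$, and $w$ is a difference of two smooth $\omega$-psh functions. Regularized maxima of $-\lambda$ with $2-R$ and with $1-R$ give such a $w$. Then $dd^cw\ge-\omega'$ for a closed semipositive form $\omega'$ cohomologous to $\omega$.

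Use (2.5) to replace the admissible forms by $2\omega$. In each error term, an index at a cut end is replaced by $t$, so that term has $D\ge g$. The total error is at most $CR^2\theta^gd^{q-p}\le CR^{-1}d^{q-p}$. By (T2), the main term is at most $CnR^{-\kappa}d^{q-p}$.

The geometric mean of the two estimates is at most $CnR^{-\kappa/2}\theta^{D'/2}d^{q-p}$. When there is a cut, $q-p\ge D'+g$, so this bound also absorbs the additive constant. Therefore
$$\int_{E_{R,t}}e^{\Phi_{j_r,j_{r+1}}}\omega_J\le CnR^{C\tau-\kappa/2}\theta^{D(J)/4}d^nW(p)W(n-q).$$
Sum over $t$ and $R$. For $C\tau\le\kappa/4$ and $B$ large, this gives the second term of (5.2).

**Step 3: induction.** By (T2), the complement of $E_n$ has $H_n^k$-mass $o(d^n)$. Apply Proposition 3.1 with $t=\delta/4$ and arbitrarily large $K$. Markov's inequality shows that $\{S_n\varphi\ge\delta n\}$ has $H_n^k$-mass $o(d^n)$.

Fix $A$ large, take $n_1$ very large, and put $\tau=A/n_1$. We have
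$$W(n)\le C_1e^{\delta\tau n}\qquad(n\le2n_1),$$
with $C_1\ge1$ independent of $A$. Indeed, for $n\le\sqrt{n_1}$ the weight is at most $e$. For larger $n$, the exceptional set contributes at most $e^{2A}\theta^{-D/4}\min(C\theta^D,o(1))=o(1)$, and Lemma 2.2 bounds the rest.

Put $\epsilon(n)=(2C_2)^{-1}(9n)^{-C_2\tau}$. We show that $W(n)\le\epsilon(n)e^{2\delta\tau n}$ for all $n\ge n_1$. For $n_1\le n\le2n_1$, this holds if $e^{\delta A}\ge4C_1C_2$ and $n_1$ is large.

For $n>2n_1$, use induction. Both halves of $n$ are at least $n/3$, so the first term of (5.2) is at most $\frac12\epsilon(n)e^{2\delta\tau n}$. The second is at most $C_1^2n^{-1}e^{2\delta\tau n}$, which obeys the same bound when $n_1$ is large. $\square$

## 6. Verification of (T1) and (T2)

### Holomorphic maps

**Lemma 6.1.** *Let $f$ be holomorphic. If $w\ge0$ and $-w$ is $A\omega$-psh, then $\int w\circ f^j\,d\eta_n\le C(A+\inf w)$ for $0\le j\le n$.*

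*Proof.* By regularization we may assume that $w$ is smooth. Compactness of normalized quasi-psh functions gives $\int w\,\omega^k\le C(A+\inf w)$. By scaling, assume $A+\inf w\le1$. Then $dd^cw$ is a difference of two semipositive forms in the class of $\omega$.

Let $\mathcal H(a)$ be the harmonic representative of a real $(i,i)$-class $a$. The $dd^c$-lemma gives $f^*\mathcal H(a)-\mathcal H(f^*a)=dd^cU(a)$, with $U(a)$ smooth and linear in $a$.

The classes $a_i=(f^*)^i[\omega^s]$ have norm $O(d^i)$. In $\int(w\circ f^j)\,\omega_0^r\wedge\omega_n^s$, replace $\omega_n^s$ successively by $(f^{n-i})^*\mathcal H(a_i)$, for $i=1,\dots,n-j$. After integration by parts, the $i$-th error is at most
$$Cd^i\int\omega_0^r\wedge\omega_j\wedge\omega_{n-i}^{s-1}\le Cd^n\theta^{n-i-j}.$$
The errors sum to $O(d^n)$. What remains is at most $Cd^{n-j}\int(w\circ f^j)\,\omega_0^r\wedge\omega_j^s$.

The classes $a'_i=(f^*)^{-i}[\omega^r]=d_k^{-i}(f^i)_*[\omega^r]$ have norm $O((d/d_k)^i)$. In the last integral, replace $\omega_0^r$ successively by $(f^i)^*\mathcal H(a'_i)$, for $i=1,\dots,j$. The $i$-th error is at most $Cd^i\delta_{s+1}(j-i+1)$, and these errors sum to $O(d^j)$. The final term is at most $Cd^j\int w\,\omega^k$. $\square$

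Taking $w=\lambda$ gives (T1). The lemma also shows that every limit of $\mu_n$ integrates all quasi-psh functions, so it gives no mass to proper analytic subsets.

For (T2), put $D=D(J)$ and $n'=j_{r+1}$. Since $f^*\omega\le C\omega$, we have $\omega_J\le C^D\omega_0^r\wedge\omega_{n'}^s$. Apply the lemma to $\lambda$ if $j\le n'$, and to $\lambda\circ f^{j-n'}$ otherwise. This gives $\int\lambda(x_j)\,\omega_J\le C^{D+1}d^n$. Hence, for a small $\kappa>0$,
$$\int_{\{\lambda(x_j)\ge R\}}\omega_J\le d^n\min(C^{D+1}/R,\ C\theta^D)\le C\theta^{D/2}R^{-\kappa}d^n.$$
Summing over $J$ gives (T2).

### Maps over $\overline{\mathbb Q}$, and families

Consider a family as in Theorem D; a single map is the case where $T$ is a point. After shrinking $T$, we may assume that $T$ is smooth and affine and that the $X_t\subset\mathbb P^e$ form a smooth family. Everything is defined over a number field $K$.

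Let $\omega$ be the Fubini–Study form. This choice is harmless: once an adapted maximal measure exists, §3 gives $\mu_n\to\mu$ for every Kähler form. Let $L_j=(f^j)^*\mathcal O(1)$, and let $\mathrm h$ denote the Weil height. Fix a finite surjection $\pi:T\to\mathbb A^b$ and put $\mathrm h(t)=\mathrm h(\pi(t))$.

We use three standard facts.

* *Siu's criterion.* If $A,B$ are nef on a projective variety of dimension $l$ and $A^l>lA^{l-1}B$, then $A-B$ is big.
* If a line bundle $A$ is big on the generic fibre of a projective family over a variety $S$, then $\mathrm h_A\ge-C(1+\mathrm h_S)$ on a dense Zariski open set. Here $\mathrm h_S\ge0$ is an ample height on $S$.
* *Zhang's inequality* [Zh, Theorem 5.2]. Let $\overline A$ be a relatively semipositive hermitian line bundle on a model of a projective $k$-fold over a number field $K'$, with $A$ ample. For any constant smaller than $\overline A^{k+1}/((k+1)[K':\mathbb Q]A^k)$, the points of height at most that constant are not Zariski dense.

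By Siu's criterion and Lemma 2.2, the following hold on the generic member of the family, for a fixed large $m$.

* $L_0+L_{2m}-3L_m$ is big on $Y_{2m}$.
* $L_m-2L_0$ is big on $\{x_0\in M\}\subset Y_m$, for the generic linear space $M$ of codimension $r$.
* $L_0-2L_m$ is big on $\{x_m\in M'\}\subset Y_m$, for the generic linear space $M'$ of codimension $s$.

The last two use $V(m)>2s\,\delta_{s-1}(m)$ and $V(m)>2r\,\delta_{s+1}(m)$. The first is a recursive inequality of the type introduced in [Xie]. It gives
$$3\mathrm h(x_m)\le\mathrm h(x_0)+\mathrm h(x_{2m})+C(1+\mathrm h(t))\tag{6.1}$$
on a dense Zariski open set.

**Lemma 6.2.** *There is $C$ such that, for each $n$ and all algebraic $t$ in a dense open set $T_n$, the points $x\in X_t(\overline{\mathbb Q})$ with $\max_{j\le n}\mathrm h(x_j)\le C(1+\mathrm h(t))$ are Zariski dense in $X_t$.*

*Proof.* We may assume that $m$ divides $n$. Let $\mathcal W$ be the irreducible variety of tuples $(t,x,M,M')$ with $x_0\in M$ and $x_n\in M'$. Put $u=1+\mathrm h(t)+\mathrm h(M)+\mathrm h(M')$. On a dense open subset of $\mathcal W$, inequality (6.1) holds along the whole orbit segment, and also
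$$2\mathrm h(x_0)\le\mathrm h(x_m)+Cu,\qquad2\mathrm h(x_n)\le\mathrm h(x_{n-m})+Cu,\qquad\mathrm h(x_{j+1})\le C(\mathrm h(x_j)+u).$$
The constants do not depend on $n$. Considering the largest of $\mathrm h(x_0),\mathrm h(x_m),\dots,\mathrm h(x_n)$ shows that it is at most $Cu$. Hence all $\mathrm h(x_j)$ are at most $Cu$.

For general $t$, the fibre $\mathcal W_t$ is irreducible and meets this open set. It dominates $X_t$. It also dominates the product of the two Grassmannians, because $V(n)>0$. That product has a fixed Zariski dense set of points of bounded height, given by roots of unity in affine charts. The preimage of this set is dense in $\mathcal W_t$, which proves the lemma. $\square$

Represent $f_t$ by homogeneous polynomials, and enlarge $Z$ to contain their common zeros. Choose a homogeneous polynomial $\sigma_t$, with coefficients in $K[T]$, which vanishes on $Z$ but not on the generic $X_t$. Put
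$$g_n(t)=\int_{X_t}\sum_{j\le n}\log^+\frac1{\|\sigma_t(x_j)\|}\,H_n^k .$$
Shrink $T_n$ so that it is defined over $K$, the intersection numbers on $\Gamma_n$ take their generic values, and $\sigma_t\not\equiv0$ on $X_t$.

For algebraic $t\in T_n$, take the closure of $\Gamma_n$ in $(\mathbb P^e)^{n+1}$ over the integers of $K(t)$. The bundles $\overline L_j$, with Fubini–Study metrics, are arithmetically nef. Put $\overline H=\sum_{j\le n}\overline L_j$. Lemma 6.2 and Zhang's inequality give
$$\overline H^{k+1}\le C[K(t):\mathbb Q](1+\mathrm h(t))\,nd^n.$$

Compute $(\deg\sigma)\,\overline L_j\cdot\overline H^k$ using the section $\sigma_t(x_j)$. The result is the $\overline H$-height of its divisor, plus the sum over all complex embeddings of $\int-\log\|\sigma_t(x_j)\|\,H_n^k$. Effective cycles have nonnegative height. The denominators of $\sigma_t$ and the positive part of $\log\|\sigma_t\|$ contribute at most $C[K(t):\mathbb Q](1+\mathrm h(t))d^n$. Summing over $j$ gives
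$$\text{average of }g_n\text{ over the }K\text{-conjugates of }t\ \le\ C(1+\mathrm h(t))\,nd^n.\tag{6.2}$$

On each $X_t$ we have $\lambda\le C_t(1+\log^+\|\sigma_t\|^{-1})$. So when $T$ is a point, (6.2) gives $\int S_{n+1}\lambda\,H_n^k\le Cnd^n$. This implies both (T1) and (T2).

For a family, fix an integer $a\ge1$. Consider the points $t$ for which every coordinate of $\pi(t)$ has the form $a(\zeta+\zeta')$, with $\zeta^q=\zeta'^q=1$, counted with multiplicity. They form a Galois-stable set of height bounded independently of $q$. As $q\to\infty$, they equidistribute towards an absolutely continuous measure $\rho$, whose density is positive almost everywhere over the polydisc of radius $2a$.

Extend $g_n$ by zero outside $T_n$. It is lower semicontinuous by Fatou's lemma, so (6.2) gives $\int g_n\,d\rho\le C_and^n$. By Fatou's lemma again, $\liminf_ng_n(t)/(nd^n)<\infty$ for $\rho$-almost every $t$.

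Almost every $t$ is generic over $\overline{\mathbb Q}$, and then $f_t$ has the same degrees as the generic member. Since $a$ is arbitrary, (T1) holds for almost every $t$. Proposition 4.1 now gives the first assertion of Theorem D.

### Proof of Theorem A(1) and A(2)

Proposition 4.1 gives an adapted maximal measure $\mu$. By §3, $\mu_n\to\mu$. Proposition 5.1 then gives A(2).

It remains to show, in the projective case, that $\mu(B)=0$ for every hypersurface section $B$. By Lemma 2.2, the hypersurface $\{x_{\lfloor n/2\rfloor}\in B\}$ of $\Gamma_n$ has volume at most $C\theta^{n/4}d^n$. By Lelong's inequality, it contains at most $C_\varepsilon\theta^{n/4}d^n$ orbit segments that are $(n,\varepsilon)$-separated. If $\mu(B)>0$, Katok's formula would give $h(\mu)<\log d$, a contradiction. $\square$

## 7. Periodic points

### End of the proofs of Theorems B and D

Let $\mu$ be an adapted maximal measure. It is mixing by §3. The bounds on its exponents in A(3) are De Thélin's theorem for ergodic adapted maximal measures [DT, Corollary 3].

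We now follow Luo–Zhou. The coding theorem of Lima–Obata–Poletti, as applied to meromorphic maps in [LZ2, §3], together with Buzzi's injective recoding [Bu], gives the following statement.

For every $\chi>0$ there are a countable Markov shift $\Sigma$ and an injective continuous equivariant map from its regular part $\Sigma^\#$ to the two-sided orbits avoiding $I\cup\operatorname{Crit}f$. The image carries every adapted ergodic measure with no exponent in $[-\chi,\chi]$. Over $\Sigma^\#$ there is a continuous invariant splitting into exponentially contracted and expanded subspaces. The set $\Sigma^\#$ contains all periodic sequences and carries all invariant probabilities.

For small $\chi$, the natural extension of $\mu$ is therefore isomorphic to a mixing measure $\widehat\mu$ on an irreducible component of $\Sigma$. All invariant measures on $\Sigma$ have entropy at most $\log d$. By Gurevich's theorem (see [LZ2, §2]), the component is positive recurrent with Perron value $d$, and $\widehat\mu$ is its Parry measure. Mixing forces the component to be aperiodic, so $\widehat\mu$ is Bernoulli.

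The convergence theorem for Markov chains gives, for each cylinder $U$ of the component,
$$d^{-n}\#\{n\text{-periodic sequences in }U\}\to\widehat\mu(U).$$
The expanded subspace has dimension $s$ throughout the component, by continuity and because $\widehat\mu$ has full support. Restrict the zeroth symbol to finite sets that exhaust the alphabet slowly enough. We obtain sets $Q_n\subset SP_n$ with
$$d^{-n}\sum_{x\in Q_n}\delta_x\to\mu.\tag{7.1}$$
This completes Theorem B and Theorem A(3).

Any complex rational map is a member $f_{t_0}$ of a family over $\overline{\mathbb Q}$, with $t_0$ generic. Almost every $f_t$ is conjugate to it by a field automorphism of $\mathbb C$, which preserves $\#P_n$. So (7.1) for one such $t$ gives $\#P_n\ge(1-o(1))d^n$. Together with $\#P_n\le Cd^n$ [LZ2, Proposition 1.4], this completes Theorem D.

### Proof of Theorem A(4)

For holomorphic maps with simple action on cohomology, Dinh–Nguyên–Vu [DNV] proved $\#P_n\le d^n+o(d^n)$. Theorem C and (7.1) therefore give A(4) for holomorphic $f$.

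Now let $f$ be defined over a number field $K$, which we may assume contains $\sqrt{-1}$. The set $P_n$ is stable under $f$ and under $\operatorname{Gal}(\overline K/K)$. Let $\nu_n$ be the uniform measure on $P_n$.

**Few periodic orbits meet a given hypersurface section $B$.** Put $j=\lfloor n/2\rfloor$. On the divisor $\{x_j\in B\}$ of $\Gamma_n$, a point of $P_n$ is an isolated solution of the equations $x_0=x_n$. These equations are sections of the globally generated bundle $L_0+L_n$. By the refined Bézout theorem [Fu, §12.2], the number of isolated solutions is at most
$$C\,L_j\cdot(L_0+L_n)^{k-1}\le C\theta^{n/2}d^n.$$
So at most $Cn\theta^{n/2}d^n=o(\#P_n)$ points of $P_n$ have an orbit meeting $B$.

If (6.1) holds at every point of a periodic orbit, the largest height on that orbit is at most $C$; compare [MS]. Hence all but $o(\#P_n)$ points of $P_n$ have orbits of uniformly bounded height.

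**Equidistribution.** We use the variational method of [SUZ], with a Monge–Ampère approximation of envelopes as in [Be]. Fix a test function $\varphi$ and $M\ge1$. Fix $j<l$ with $\min(j,l-j)$ large in terms of $M$.

On a model of $Y_l$, put $\overline A=\overline L_0+\overline L_l+\varepsilon\overline A'$. Here $\overline A'$ is arithmetically ample with Kähler curvature, and $\varepsilon>0$ is a small rational number. Let $\Omega$ be the curvature of $\overline A$, and let $w=\int\Omega^k$.

Since $L_0$ is big, $\mathrm h_{\overline A'}\le C_l(1+\mathrm h)$ on a Zariski open set. So for small $\varepsilon$, all but $o(\#P_n)$ points of $P_n$ satisfy $\mathrm h_{\overline A}\le C$, with $C$ independent of $M,j,l$.

Put $v=M\varphi\circ f^j$ and $\Xi=(\Omega+M\omega_j)^k$. By Lemma 2.2, our choices ensure that
$$\int\Xi\le(1+1/M)w,\qquad\|\Omega^k/w-\eta_l\|\le1/M.$$
By the Aubin–Yau theorem, there is a smooth $u$ with $\Omega_u:=\Omega+dd^cu>0$ and $\Omega_u^k=e^{u-v}\Xi$. At a maximum of $u-v$ we have $\Omega_u\le\Omega+M\omega_j$, so $u\le v$ everywhere.

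Both $\Omega_u^k$ and $\Omega^k$ have mass $w$ and are bounded by $\Xi$. Hence $\|\Omega_u^k-\Omega^k\|\le2w/M$. Also $\int(v-u)\Omega_u^k=\int(v-u)e^{u-v}\Xi\le w$. Since $\int u\,\Omega_u^i\wedge\Omega^{k-i}$ is nonincreasing in $i$, we get
$$\mathcal E:=\frac1{(k+1)w}\sum_{i=0}^k\int u\,\Omega_u^i\wedge\Omega^{k-i}\ \ge\ \frac1w\int u\,\Omega_u^k\ \ge\ M\int\varphi\circ f^j\,d\eta_l-4.$$

Multiply the metric of $\overline A$ by $e^{-u}$ at the given complex place, with the convention $dd^c=\frac i\pi\partial\bar\partial$. Put $c_K=2/[K:\mathbb Q]$. The normalized self-intersection in Zhang's inequality was nonnegative, and it changes by $c_K\mathcal E$. The height of a point changes by $c_K$ times the average of $u$ over its $K$-conjugates.

By Zhang's inequality, this average is at least $\mathcal E-C$ for all but $o(\#P_n)$ points of $P_n$. Since $u\le v$ and $\nu_n$ is invariant,
$$\liminf_n\int\varphi\,d\nu_n\ge\int\varphi\circ f^j\,d\eta_l-C/M.$$
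Average over the allowed $j$, let $l\to\infty$, and then let $M\to\infty$. We obtain $\liminf\int\varphi\,d\nu_n\ge\int\varphi\,d\mu$. The same holds for $-\varphi$, so $\nu_n\to\mu$.

Finally, $SP_n$ is invariant, and by (7.1) it contains a proportion of $P_n$ that is bounded below. Any limit of the uniform measures on $SP_n$ is therefore invariant and at most $C\mu$. By ergodicity it equals $\mu$. $\square$

## References

[BD] E. Bedford, J. Diller, Energy and invariant measures for birational surface maps, *Duke Math. J.* 128 (2005).

[BLS] E. Bedford, M. Lyubich, J. Smillie, *Invent. Math.* 112 (1993), 77–125, and 114 (1993), 277–288.

[Be] R. Berman, From Monge–Ampère equations to envelopes and geodesic rays in the zero temperature limit, *Math. Z.* 291 (2019).

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, Monge–Ampère equations in big cohomology classes, *Acta Math.* 205 (2010).

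[Bu] J. Buzzi, The degree of Bowen factors and injective codings of diffeomorphisms, *J. Mod. Dyn.* 16 (2020).

[Ca] S. Cantat, Dynamique des automorphismes des surfaces K3, *Acta Math.* 187 (2001).

[DT] H. De Thélin, Sur les exposants de Lyapounov des applications méromorphes, *Invent. Math.* 172 (2008).

[DTD] H. De Thélin, T.-C. Dinh, Dynamics of automorphisms on compact Kähler manifolds, *Adv. Math.* 229 (2012).

[DTV] H. De Thélin, G. Vigny, Entropy of meromorphic maps and dynamics of birational maps, *Mém. Soc. Math. Fr.* 122 (2010).

[DDG] J. Diller, R. Dujardin, V. Guedj, Dynamics of meromorphic maps with small topological degree III, *Ann. Sci. ÉNS* 43 (2010).

[Di] T.-C. Dinh, Suites d'applications méromorphes multivaluées et courants laminaires, *J. Geom. Anal.* 15 (2005).

[DNT] T.-C. Dinh, V.-A. Nguyên, T. T. Truong, Equidistribution for meromorphic maps with dominant topological degree, *Indiana Univ. Math. J.* 64 (2015).

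[DNV] T.-C. Dinh, V.-A. Nguyên, D.-V. Vu, Super-potentials, densities of currents and number of periodic points for holomorphic maps, *Adv. Math.* 331 (2018).

[DS1] T.-C. Dinh, N. Sibony, Une borne supérieure pour l'entropie topologique d'une application rationnelle, *Ann. of Math.* 161 (2005).

[DS2] T.-C. Dinh, N. Sibony, Super-potentials for currents on compact Kähler manifolds and dynamics of automorphisms, *J. Algebraic Geom.* 19 (2010).

[Du] R. Dujardin, Laminar currents and birational dynamics, *Duke Math. J.* 131 (2006).

[Fu] W. Fulton, *Intersection Theory*, Springer.

[Gr1] M. Gromov, On the entropy of holomorphic maps, *Enseign. Math.* 49 (2003).

[Gr2] M. Gromov, Entropy, homology and semialgebraic geometry, *Séminaire Bourbaki*, exposé 663.

[Gu1] V. Guedj, Entropie topologique des applications méromorphes, *Ergodic Theory Dynam. Systems* 25 (2005).

[Gu2] V. Guedj, Ergodic properties of rational mappings with large topological degree, *Ann. of Math.* 161 (2005).

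[Hu] F. Hu, Degree growth of rational and meromorphic self-maps, arXiv:2610.18094.

[JR] M. Jonsson, P. Reschke, On the complex dynamics of birational surface maps defined over number fields, *J. Reine Angew. Math.* 744 (2018).

[Ka] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[Le] F. Ledrappier, Mesures d'équilibre d'entropie complètement positive, *Astérisque* 50 (1977).

[LX] B. Lehmann, J. Xiao, Correspondences between convex geometry and complex geometry, *Épijournal Géom. Algébrique* 1 (2017).

[Li] X. Li, Counting periodic points of rational self-maps of projective varieties, arXiv:2611.32875.

[LZ1] M. Luo, Q. Zhou, Equidistribution of saddle periodic points for automorphisms on compact Kähler manifolds, arXiv:2609.30204.

[LZ2] M. Luo, Q. Zhou, Measures of maximal entropy for meromorphic maps on compact Kähler manifolds, arXiv:2610.28617.

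[MS] Y. Matsuzawa, K. Sano, On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties, arXiv:2603.09010.

[Po] D. Popovici, Sufficient bigness criterion for differences of two nef classes, *Math. Ann.* 364 (2016).

[SUZ] L. Szpiro, E. Ullmo, S. Zhang, Équirépartition des petits points, *Invent. Math.* 127 (1997).

[Xie] J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.

[Yo] Y. Yomdin, Volume growth and entropy, *Israel J. Math.* 57 (1987).

[Zh] S. Zhang, Positive line bundles on arithmetic varieties, *J. Amer. Math. Soc.* 8 (1995).
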